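\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,indentfirst,theorem}
\numberwithin{equation}{section}
\def\Id{\hbox{\rm Id}}
\def\div{\hbox{\rm div}\,}
\def\d{\partial}
\def\ep{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\x}{{\mathsf x}}
\newcommand{\s}{{\mathsf s}}
\newcommand{\pp}{{\mathsf p}}
\newcommand{\ee}{{\mathsf e}}
\newcommand{\rr}{{\mathsf r}}
\newcommand{\cc}{{\mathsf c}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
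\newtheorem{rem}{Remark}
\newenvironment{p}{\smallbreak\noindent\textit{\textbf{Proof:}}~}
{\hfill\rule{2.1mm}{2.1mm}\smallbreak}

\begin{document}

\centerline{\large\bf Finite-time collision of smooth drops}
\centerline{\large\bf in incompressible flows with piecewise constant density}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the two-dimensional inhomogeneous Navier-Stokes equations with density-dependent viscosity form singularities in finite time, \emph{without external force} and without vacuum. The density is piecewise constant: two drops with disjoint $C^\infty$ boundaries are immersed in a third fluid, and the velocity is $C^\infty$ in each phase. At a finite time the drops collide, and the curvature of their boundaries and the gradient of the velocity blow up. This occurs for every nonconstant continuous viscosity law, with an arbitrarily small viscosity contrast. The mechanism is an amplification of the strain by two opposite wedges, which is of second order in the contrast.
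\end{abstract}

\noindent{\it MSC:} 35Q30, 35B44, 35R35, 76D05

\noindent{\it Key words:} Inhomogeneous Navier-Stokes equations, piecewise constant density, variable viscosity, density patches, blow-up, collision.

\section*{Introduction}

A mixture of immiscible incompressible fluids without surface tension is governed by the system
\begin{equation}\label{NSE}
\begin{array}{lcr}
\rho_t+v\cdot\nabla\rho=0&\mbox{in}&\T^2\times(0,T),\\
\rho v_t+\rho v\cdot\nabla v-\div(2\mu\,\D v)+\nabla Q=0&\mbox{in}&\T^2\times(0,T),\\
\div v=0&\mbox{in}&\T^2\times(0,T).
\end{array}
\end{equation}
Here $\T=\R/2\pi\mathbb Z$, $\D v$ is the symmetric part of $\nabla v$, and the viscosity $\mu=\mu(\rho)$ is a positive continuous function. P.-L. Lions \cite{Lions} constructed global weak solutions, and asked whether a drop with a regular boundary keeps its regularity.

For constant viscosity, Danchin and Mucha \cite{DM} obtained unique solutions with piecewise constant density. These are local in time for arbitrary jumps and, in dimension two, global for small jumps. Their velocity is Lipschitz, so interfaces can neither break nor meet. The restrictions on the data were later removed \cite{PZZ,DM2,HSWZ}, and the propagation of interface regularity is now well understood \cite{LZ,GG1,DM2}.

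Different fluids usually have different viscosities, though. In that case the global regularity theorems require the viscosity contrast to be small \cite{Des,AZ,PZ,GG2,GGL}, or the velocity to be small in terms of the interfaces \cite{LZi}. The large data problem is recorded as open in \cite{LZi}. Self-intersections of the free surface of a single viscous fluid were found in \cite{CCFGG}. They use the absence of an outer fluid, and between two inviscid fluids they cannot occur as long as the interface stays smooth \cite{FIL}. Recent constructions of singularities for related models either use an external force, as for the inhomogeneous Euler equations \cite{CLM} and the three-dimensional Navier-Stokes equations (see \cite{LR} for a proof of the result of OpenAI), or concern inviscid models \cite{Zheng,Dai}.

We show that global regularity fails for the unforced system \eqref{NSE} in the class of piecewise constant densities with $C^\infty$ interfaces. There are two statements.
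\begin{itemize}
\item For an open set of triples of viscosities, containing triples of arbitrarily close values, and for arbitrary positive densities, two smooth drops can collide in finite time.
\item Such a collision exists for every nonconstant law $\mu(\rho)$. Constant viscosity is thus exactly the condition under which smooth drops never meet.
\end{itemize}

Section \ref{s:main} contains the statements and the idea of the proof. Section \ref{s:linear} deals with the stationary Stokes system. In Section \ref{s:coord} we rewrite the motion of the interfaces in coordinates adapted to the collision, and in Section \ref{s:velocity} we control inertia. The solution is constructed in Section \ref{s:existence} and shown to be smooth in Section \ref{s:smooth}. An estimate for layer potentials is left to the Appendix.

\section{Main results}\label{s:main}

By a \emph{smooth two-drop flow} on $[0,T)$ we mean a distributional solution of \eqref{NSE} with the following structure. There are two simply connected domains $D_\pm(t)$ with disjoint closures, whose boundaries are $C^\infty$ in space and time. The pair $(\rho,\mu)$ equals positive constants $(\rho_\pm,\mu_\pm)$ in $D_\pm(t)$ and $(\rho_\circ,\mu_\circ)$ elsewhere. The velocity is continuous, and $(v,Q)$ is $C^\infty$ in each phase up to the interfaces, for $0\le t<T$.

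\begin{theo}\label{th:main}
Let $0<\theta_*<\pi/2$. There is $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, let $\rho_\circ,\rho_+,\rho_-,\mu_\circ$ be any positive numbers, and set
\begin{equation}\label{visc}
\mu_\pm=\mu_\circ\,(1\pm\delta-\delta^2\cos^2\theta_*),\qquad \alpha=\frac{\delta^2}{\pi}\sin2\theta_*,\qquad T=\frac{\rho_\circ}{2\mu_\circ}\cdotp
\end{equation}
Then there exist a smooth two-drop flow on $[0,T)$ and $c>0$ such that the distance $d(t)$ between the drops satisfies
$$
c\,e^{-2T/(T-t)}\le d(t)\le c^{-1}e^{-2T/(T-t)}.
$$
The maximal curvature of each interface is at least $c/d(t)$, and
$$
\|\nabla v(t)\|_{L_\infty}\ge c\,d(t)^{-\alpha/2}.
$$
In particular $\nabla v\notin L_1(0,T;L_\infty)$.
\end{theo}

If $\mu(\rho)$ is continuous and not constant, its range contains an interval. Take $\mu_\circ$ inside that interval. For small $\delta$, the three viscosities in \eqref{visc} are then values of $\mu$. This gives our second result.

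\begin{theo}\label{th:law}
Let $\mu$ be a positive, continuous and nonconstant function on an interval of $(0,\infty)$. Then System \eqref{NSE} has a smooth two-drop flow which becomes singular in finite time as in Theorem \ref{th:main}. The ratio $\sup\mu(\rho)/\inf\mu(\rho)$ may be taken arbitrarily close to $1$.
\end{theo}

\begin{rem}
If $\mu$ is constant, then $\nabla v\in L_1(0,T;L_\infty)$ for all $T$ by \cite{DM2}, and no collision occurs. By adding a dummy variable, Theorem \ref{th:law} also gives singular solutions on $\T^3$.
\end{rem}

\begin{rem}
The proof needs three phases. It does not cover a single drop, or a continuous density. We do not claim that the collision is stable: the initial interfaces are selected by the construction.
\end{rem}

Here is the mechanism. Near the collision point, the drops fill two opposite wedges of opening close to $\theta_*$, whose tips are rounded at a scale $L(t)$. The flow has a saddle there. It carries each interface towards the tip along one edge, and away from it along the other. One drop is more viscous than the ambient fluid and the other is less viscous. Their contributions to the strain at the saddle therefore cancel at order $\delta$. At order $\delta^2$ they amplify it, and the strain at distance $r$ behaves like $r^{-\alpha}$. Particles can then reach the saddle in finite time. The turnover time $L^\alpha$ at the tips is so short that $L(t)$ may be \emph{prescribed}. We determine the incoming edges by solving backward in time and the outgoing edges by solving forward. As $L$ vanishes to infinite order at $t=T$, the initial interfaces turn out to be $C^\infty$.

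Several ideas are borrowed. Extracting the linear part of the velocity scale by scale goes back to \cite{KS}, and was used for corners of vortex patches in \cite{EJ}. The reduction to a slow evolution in $\log r$ by means of a small parameter is in the spirit of \cite{El}. Blow-up at a prescribed rate, by slow modulation of a steady profile, appears in \cite{KST}. The forward-backward integration is the Lyapunov-Perron method. Finally, as in \cite{DM} (see also \cite{Hoff}), we estimate the velocity by differentiating in time in coordinates that freeze the density.

By scaling and translation in time, we assume from now on that $\rho_\circ=\mu_\circ=1$ and that the time interval in Theorem \ref{th:main} is $[-1/2,0)$. We put
$$
m_\pm=\mu_\pm-1,\qquad c_*=\cos\theta_*,\qquad\kappa=2\delta^2/\pi,\qquad\gamma=3/4 .
$$
We write $L_qL_p$ for $L_q(-1,1;L_p)$. The drops will be very small, and will be placed near the saddle of the explicit solution
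$$
\bar v=e^{-t}\bigl(\cot(\theta_*/2)\sin x_2,\ \tan(\theta_*/2)\sin x_1\bigr)
$$
of the homogeneous Navier-Stokes equations. We have $\nabla\bar v(t,0)=e^{-t}A_*$, where $A_*$ has the eigenvalues $-1$ and $1$ in the directions of angles $-\theta_*/2$ and $\theta_*/2$.

\section{Some linear estimates}\label{s:linear}

We use the following classical facts on the system
\begin{equation}\label{stokes}
-\div(2\mu\,\D u)+\nabla P=f+\div F,\qquad\div u=g .
\end{equation}

\begin{lem}\label{l:stokes}
Let $\|\mu-1\|_{L_\infty}$ be small enough.

{\rm(a)} On $\T^2$, if $P$ has mean zero and $2\le p\le200$, then
$$\|\nabla u,P\|_{L_p}\le C(\|f\|_{L_2}+\|F,g\|_{L_p}).$$

{\rm(b)} Let the ball $B_2$ be divided by a curve from a fixed bounded family of $C^{1,\gamma}$ graphs, and let $\mu$ be constant on each side. Then, H\"older norms being taken on each side,
$$\|\nabla u,P\|_{C^\gamma(B_1)}\le C\bigl(\|F,g\|_{C^\gamma(B_2)}+\|f\|_{L_8(B_2)}+\|\nabla u,P\|_{L_2(B_2)}\bigr).$$
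If the curve is $C^{l,\gamma}$ with $l\ge2$, and if $F,g\in C^{l-1,\gamma}$ and $f\in C^{l-2,\gamma}$ on each side, then $\nabla u,P\in C^{l-1,\gamma}$ on each side.
\end{lem}

For $\mu\equiv1$, the two inequalities follow from the boundedness of even Calder\'on-Zygmund operators on $L_p$ and on piecewise H\"older functions \cite{MOV}. A Neumann series gives the general case. The last assertion is Schauder theory for transmission problems \cite{ADN}.

Next we recall the boundary integral equation for viscous drops \cite{RA}. Let $\mathcal G$ be the convolution with the fundamental solution of the Stokes system in $\R^2$. The double layer kernel is the matrix-valued $1$-form in $x'$
$$
K(x,x')=\frac1\pi\,\frac{(x'-x)\otimes(x'-x)}{|x'-x|^2}\;d\arg(x'-x).
$$
It is divergence free in $x$. All boundaries are integrated counterclockwise. We denote by $K^0(x')=K(0,x')$ and $K^1(x,x')=x\cdot\nabla_xK(0,x')$ the first two terms of the Taylor expansion in $x$.

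\begin{lem}\label{l:bie}
Let $D_\pm\subset\R^2$ be bounded $C^{2,\gamma}$ domains with disjoint closures. Let $v$ be Lipschitz and divergence free, and let $u=v-\mathcal G\,\div(2(\mu-1)\D v)$. Then
\begin{equation}\label{bie}
\Bigl(1+\frac{m_\pm}2\Bigr)v(x)-\sum_{i=\pm}m_i\int_{\d D_i}K(x,x')v(x')=u(x)\quad\mbox{for }x\in\d D_\pm .
\end{equation}
If a $C^{1,\gamma}$ function on $\d D_+\cup\d D_-$ solves \eqref{bie} with a constant right-hand side, then it equals that constant.
\end{lem}
\begin{p}
Green's formula gives $\mu v=u+\sum m_i\int Kv$ off the interfaces. The jump relations for the double layer \cite{Lad} then give \eqref{bie}. Constants solve \eqref{bie} with themselves as right-hand side. If $U$ solves the homogeneous equation, then $\mu^{-1}\sum m_i\int KU$ is a Stokes flow in each phase. It has the trace $U$ from both sides, has continuous normal stress, and is $O(1/|x|)$ at infinity. It vanishes by the energy identity, so $U=0$.
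\end{p}

The next lemma is proved in the Appendix.

\begin{lem}\label{l:layer}
Let $l\in\{1,2\}$, let $I$ be an interval and let $\varsigma\in C_c^\infty(I)$. Let $X$ range over a bounded set of $C^{l,\gamma}(I;\R^2)$ on which one component of $X'$ has a positive lower bound. Then the map
$$(X,U)\mapsto\int_IK(X(\cdot),X(\xi'))\,\varsigma(\xi')U(\xi')$$
is smooth from $C^{l,\gamma}\times C^{l,\gamma}$ to $C^{l,\gamma}$, and its derivatives are bounded on bounded sets. If $X\in C^{2,\gamma}$, it is also bounded on $C^\gamma$ as an operator acting on $U$.
\end{lem}

We now come to the computation on which the paper rests. Let $e_j=(\cos\phi_j,\sin\phi_j)$ for $j=1,2$, with $\theta=\phi_2-\phi_1$ close to $\theta_*$. Let $B$ be the matrix with columns $e_1,e_2$, and $\cR$ the rotation of angle $(\phi_1+\phi_2)/2$. We identify a traceless matrix $A$ with the triple $(q,\sigma,\omega)$ given by
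$$
\cR^{-1}A\cR=\begin{pmatrix}q&\sigma-\omega\\ \sigma+\omega&-q\end{pmatrix}.
$$
Then $e_j\cdot Ae_j=a_j$ and $e_j^\perp\cdot Ae_j=\omega+S_j$, where
$$
a_j=q\cos\theta+(-1)^j\sigma\sin\theta,\qquad S_j=\sigma\cos\theta-(-1)^jq\sin\theta .
$$
If $e_j$ is rotated while $A$ is fixed, the derivatives of $a_j$ and $S_j$ with respect to the angle are $2S_j$ and $-2a_j$. When the two directions are transported by $A$, that is when
\begin{equation}\label{proj}
\d_t\phi_j=e_j^\perp\cdot Ae_j,
\end{equation}
we have $\d_t\theta=-2q\sin\theta$. We set $G(\theta)=\sin^2\theta\,(\cos^2\theta-c_*^2)$ and
$$
\cM A=\sin\theta\,\Bigl(q\cos\theta\,(\cos^2\theta-2\sin^2\theta-c_*^2),\ \ \sigma\cos\theta\,(\sin^2\theta+c_*^2),\ \ -c_*^2\sigma\Bigr).
$$
For $y=(r,0)$ or $y=(0,r)$ with $r>0$, consider
\begin{equation}\label{rays}
\begin{gathered}
X_\pm=\pm By-\tfrac\delta2\,r\cos\theta\,(e_1+e_2),\qquad U_\pm=AX_\pm+\delta U^1,\\
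U^1=\sin\theta\,(S_2y_1e_2-S_1y_2e_1).
\end{gathered}
\end{equation}
Thus $X_+$ and $X_-$ describe the boundaries of two nearly opposite wedges, and $U_\pm$ is a velocity on them.

\begin{lem}\label{l:wedge}
The following statements hold, with remainders that are linear in $A$ and smooth in $(\theta,\delta)$.

{\rm(a)} Under \eqref{proj}, the angular velocity of each of the four rays is that given by $U_\pm$, up to $O(\delta^2)$.

{\rm(b)} If $\chi$ is smooth, equals $0$ on $(-\infty,-1]$ and equals $1$ on $[1,\infty)$, then
$$
\sum_{i=\pm}m_i\int\Bigl(K-\chi\bigl(\log\tfrac{r'}r\bigr)K^1\Bigr)(X_\pm,X_i')\,U_i'-\frac{m_\pm}2U_\pm=\delta U^1+O(\delta^2r),
$$
where primes refer to the variable of integration.

{\rm(c)} The sum of $m_iK^1(x,X_i)U_i$ over the four oriented rays, at a common value of $r$, is $(\kappa\cM A+O(\delta^3))\,x\,dr/r$.

{\rm(d)} For $j=1,2$ we have $(-1)^j\bigl(a_jG-q\sin\theta\,G'\bigr)=e_j^\perp\cdot(\cM A)e_j$.
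\end{lem}
\begin{p}
Let $\Lambda=-\frac12\sin\theta\cos\theta$. Up to $O(\delta^2)$, the edges of the wedge $\pm X_\pm$ have the angles $\phi_1\pm\delta\Lambda$ and $\phi_2\mp\delta\Lambda$. At order $\delta$, assertion (a) amounts to the identities
$$
-2q\sin\theta\,\Lambda'+2a_1\Lambda=S_2\sin^2\theta,\qquad 2q\sin\theta\,\Lambda'-2a_2\Lambda=S_1\sin^2\theta .
$$
They are checked by comparing the coefficients of $q$ and of $\sigma$. The same comparison proves (d).

In (b), at order $\delta$, the four rays form the oriented line $\R e_1$ with weight $\delta$ and the oriented line $\R e_2$ with weight $-\delta$. The terms $K^1$ from opposite rays cancel. With $\nu=e_j^\perp\cdot x$, we have $\int_{\R e_j}K=\frac12({\rm sgn}\,\nu)\,\Id$. Taking a symmetric principal value at infinity,
$$
\int_{\R e_j}K\,A(x'-x)=\frac\nu\pi\int_\R\frac{(\tau e_j-\nu e_j^\perp)\bigl(a_j(\tau^2-\nu^2)-2S_j\tau\nu\bigr)}{(\tau^2+\nu^2)^2}\,d\tau=-S_j|\nu|\,e_j .
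$$
At $x=\pm By$ the weighted sum of the two integrals of $KAx'$ is therefore $\pm\frac\delta2Ax+\delta U^1$. This is (b).

On an outgoing ray of direction $e$ we have $K^1(x,X)U=\frac a\pi\,\Pi x\,\frac{dr}r$, where $\Pi=e\otimes e^\perp$ and $a=U\cdot X/|X|^2$. On the $j$-th edge of $X_\pm$, \eqref{rays} gives $a=a_j\mp2\delta q\sin^2\theta\cos\theta+O(\delta^2)$. So the terms of order $\delta$ in (c) cancel, and the term of order $\delta^2$ is $\kappa$ times
$$
-c_*^2(a_1\Pi_1-a_2\Pi_2)-2q\sin^2\theta\cos\theta\,(\Pi_1-\Pi_2)+\Lambda(a_1\Pi_1'+a_2\Pi_2').
$$
Here $\Pi_j=\frac12(-(-1)^j\sin\theta,\cos\theta,-1)$, and its derivative with respect to the angle is $\Pi_j'=-(\cos\theta,(-1)^j\sin\theta,0)$. The sum equals $\cM A$.
\end{p}

For $\theta=\theta_*$ and $\cR=\Id$ we have $A_*=(0,1,-c_*)/\sin\theta_*$, and hence $\kappa\cM A_*=\alpha A_*$. This is the amplification described above.

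\section{Coordinates adapted to the collision}\label{s:coord}

We work on the time interval $[-1,1]$. We choose first $\delta$ small, then $s_0\ge\delta^{-9}$ large, and then the size $\ell$ of the drops small. The scale of the tips is
$$
L(t)=\exp\bigl(-s_0-(t^2+\ep^2)^{-1/2}\bigr),\qquad0<\ep\le1 .
$$
\emph{No constant will depend on $\ep$}, which is sent to $0$ at the end. In the present section the constants do not depend on $\delta$, $s_0$ or $\ell$ either, unless this is stated.

\subsection{The unknowns}

Let $\xi\in\R/30\mathbb Z$. Let $r_0(\xi)=|\xi|$ for $|\xi|\le10$, with $r_0$ smooth for $\xi\ne0$ and $10\le r_0\le15$ elsewhere. Fix a simple closed curve $Y^0(\xi)$ in the closed first quadrant, smooth and regular for $\xi\ne0$, and equal to $\frac12(|\xi|-\xi,|\xi|+\xi)$ for $|\xi|\le10$. Let $Y$ solve
$$
Y_t+e^{-t}r_0Y_\xi=e^{-t}JY,\qquad Y|_{t=0}=Y^0,\qquad J={\rm diag}(-1,1).
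$$
Then $Y=Y^0$ for $|\xi|\le1$. Choose a smooth field $n(t,\xi)$ with $\det(Y_\xi,n)=-1$ and $n=(1,1)$ for $|\xi|\le1$. We round off the corner by setting
$$
r=\sqrt{r_0^2+L^2},\qquad y=Y+\tfrac12(r-r_0)(1,1).
$$
For $|\xi|\le1$ this is the hyperbola $y_1y_2=L^2/4$, and $ry_\xi=Jy$. Everywhere $|y|$ is comparable to $r$.

The \emph{depth} of a point of the curve is $\s=5-\log r\ge2$, and the depth of the tip is $s_c(t)=5-\log L(t)$. For $s\ge0$ we introduce the weights
$$
\varpi=\delta^{3/2}+e^{-s/4}+e^{-|s-s_c|/4},\qquad W_k=(1+\delta^3s/k)^{3k},\qquad W_0=1 .
$$
On the curve they are evaluated at $s=\s$. Note that $0\le\d_s\log W_k\le3\delta^3$ for all $k$, that $W_jW_k\le C_{j,k}W_{j+k}$, and that
\begin{equation}\label{Lt}
|\d_t^j\log L|\le C_js_c^{2j}\le C_jW_j(s_c)\qquad(j\ge1).
\end{equation}

The unknown is $\x=(h,w,R,\beta)$. Here $h=h_\pm(t,\xi)\in\R$, $w=w_\pm(t,\xi)\in\R^2$, $R(t,s)$ is a traceless matrix, and $\beta=(\beta_1,\beta_2)(t,s)$. For a function of $\xi$, let $|f|_l(\xi)$ be the $C^{l,\gamma}$ norm of $f(\xi+r(\xi)\,\cdot)$ on $[-\frac14,\frac14]$. For a function of $s$, let $|f|_l(s)$ be its $W^{10}_\infty$ norm on $[s,s+1]$, whatever $l$ is. At each time we set
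$$
[f]_{l,k}=\sup\frac{|f|_l}{\varpi W_k},\qquad
\|\x\|_{l,k}=\delta^{-\frac28}[h]_{l,k}+\delta^{-\frac38}[w]_{l,k}+\delta^{-\frac98}[R]_{l,k}+\delta^{-1}[\beta]_{l,k}.
$$

Given $\x$, we define angles $\phi_j(t,s)$ and a traceless matrix $A(t,s)$ by the differential equations in $s$
\begin{equation}\label{slow}
\begin{array}{ll}
\d_s\phi_j=(-1)^j\frac\kappa2G(\theta)+\beta_j,&\phi_j|_{s=0}=(-1)^j\theta_*/2,\\[1ex]
\d_sA=\kappa\cM A+\lambda\,\cR R\cR^{-1},\qquad&A|_{s=0}=e^{-t}A_* .
\end{array}
\end{equation}
The notation is that of Section \ref{s:linear}, and $\lambda=\sigma\sin\theta_*$. Evaluating these fields at $s=\s(t,\xi)$, we put
\begin{equation}\label{ansatz}
\begin{gathered}
X_\pm=\pm B\tilde y_\pm,\qquad\tilde y_\pm=y+rg_\pm n,\qquad g_\pm=h_\pm\mp\tfrac\delta2\cos\theta,\\
U_\pm=AX_\pm+\delta U^1\pm\lambda rBw_\pm .
\end{gathered}
\end{equation}
The interfaces will be $z(t)+\ell X_\pm$, and the velocity on them will be $\dot z+\ell U_\pm$.

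We need to bound functions of $\x$ together with their derivatives. Let $f$ depend on $t$ and on $\x$, for $\|\x\|_{2,0}\le2$. We write $f=\cO(g)$ if, for $l=1,2$ and all $j,n\ge0$,
\begin{equation}\label{O}
\bigl|\hat\d_t^{\,j}D^nf[\dot\x_1,\dots,\dot\x_n]\bigr|_l\le Cg\,W_{j+k_1+\dots+k_n}\prod_i\|\dot\x_i\|_{l,k_i},
\end{equation}
\emph{where $C$ is independent of $k_1$ when $(j,n)=(0,1)$}. Here $D$ is the Fr\'echet derivative in $\x$, and $\hat\d_t$ is the time derivative at fixed $\x$. Since $\s$ depends on $t$, each $\hat\d_t$ may cost one $s$-derivative of $R$ and $\beta$. For $j>6$ it is therefore understood that these two components are measured in $W^{j+4}_\infty$.

\begin{lem}\label{l:slow}
If $\|\x\|_{2,0}\le2$, then \eqref{slow} has a solution for all $s\ge0$. With $\pp=(\theta-\theta_*,\,q/\sigma,\,\omega/\sigma+c_*)$, we have
$$
\pp=\cO(\delta^{\frac12}),\qquad\d_s(\pp,\phi_j,\log\lambda)=\cO(\delta^{\frac12}\varpi),\qquad t+\log\lambda-\alpha s=\cO(\delta+\delta^{\frac52}s).
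$$
In particular $\lambda\ge ce^{\alpha s/2}$, and $(1+\delta^2s)^jW_j\le C_j\lambda$ for all $j$.
\end{lem}
\begin{p}
System \eqref{slow} gives $\pp(0)=0$ and
$$
\d_s\pp=\kappa\,\mathsf G(\pp)+\mathsf L(\pp)(R,\beta),\qquad\d_s\log\lambda=\alpha+\kappa\,\mathsf G_0(\pp)+\mathsf L_0(\pp)(R,\beta).
$$
The coefficients are smooth near $0$, the last terms are linear in $(R,\beta)$, and $\mathsf G(0)=0$, $\mathsf G_0(0)=0$. The matrix $D\mathsf G(0)$ is triangular. Its diagonal entries are $-\sin\theta_*\cos\theta_*$ times $2\sin^2\theta_*$, $1+2\sin^2\theta_*$ and $1$, so they are negative. As long as $\pp$ is small, Duhamel's formula gives
$$
|\pp(s)|\le C\int_0^se^{-c\delta^2(s-s')}\delta\varpi(s')\,ds'\le C\delta^{1/2}.
$$
Hence $\pp$ stays small. Each Fr\'echet derivative of $\pp$ solves a linear equation with matrix $\kappa D\mathsf G(0)+O(\delta\varpi)$. Since $\delta\varpi$ is the sum of $\delta^{5/2}$ and of a function with integral $O(\delta)$, its propagator is bounded by $Ce^{-c\delta^2(s-s')}$. By induction on $n$, the source is bounded by $C\delta\varpi W_{k_1+\dots+k_n}\prod\|\dot\x_i\|$. As the weights $W_k$ increase, the same integral gives $\pp=\cO(\delta^{1/2})$. The $s$-derivatives and $\lambda$ are then read off from the equations.
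\end{p}

Since $\lambda$ grows exponentially in $s$, \eqref{Lt} shows that, for $s_0$ large,
\begin{equation}\label{adiab}
e^{-|s-s_c|/4}s_c^{100}\le\delta^3\lambda(s),\qquad\mbox{and in particular}\quad|\d_t\log\varpi|\le\delta\lambda .
\end{equation}

\subsection{The reduced system}

We first split \eqref{bie} into a part which is linear in $x$ at each scale, and a remainder. Fix $\chi$ as in Lemma \ref{l:wedge}, and let
\begin{align*}
\cN_\pm&=\sum_im_i\int\bigl(K-K^0-\chi(\s-\s')K^1\bigr)(X_\pm,X_i')\,U_i',\\
\mathcal I(s)\,x&=\sum_im_i\int\chi'(s-\s')K^1(x,X_i')\,U_i' .
\end{align*}
The matrix $\mathcal I(s)$ is traceless. We define $F_w$, $F_R$ and $F_\beta$ by
\begin{align*}
\pm\lambda rBF_{w,\pm}&=\cN_\pm-\tfrac12m_\pm U_\pm-\delta U^1,\\
\lambda\,\cR F_R\cR^{-1}&=\chi(s_c+1-s)\,(\mathcal I-\kappa\cM A),\\
F_{\beta,j}&=e_j^\perp\cdot\cR R\cR^{-1}e_j+2\bigl((-1)^j-a_j/\lambda\bigr)\beta_j .
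\end{align*}

The interfaces move with the fluid if $X_t+VX_\xi=U$ for some scalar $V=V_\pm$. Write $D_t=\d_t+V\d_\xi$. If \eqref{proj} holds at every depth, then $\d_te_j=Ae_j-a_je_j$, and this condition becomes
\begin{equation}\label{kin}
D_t\tilde y+(D_t\s)\,B^{-1}B_s\,\tilde y={\rm diag}(a_1,a_2)\,\tilde y\pm\delta B^{-1}U^1+\lambda rw .
\end{equation}
In $D_t\tilde y$ we replace $\d_t\theta$ by $-2q\sin\theta$. Then \eqref{kin} is a linear $2\times2$ system for $V$ and $rD_th$, whose matrix is close to $(y_\xi,n)$. Its solution \emph{defines} $V$ and a function $F_h$ such that \eqref{kin} is equivalent to $D_t(r^2h)=VrF_h$. Both $V$ and $F_h$ depend on $h$ and $w$ pointwise, without derivatives.

The reduced system is
\begin{equation}\label{red}
\begin{array}{ll}
w=F_w+E,&R=F_R,\\[1ex]
(V^{-1}\d_t+\d_\xi)(r^2h)=rF_h,\qquad&\lambda^{-1}\d_t\beta_j+2(-1)^j\beta_j=F_{\beta,j}.
\end{array}
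\end{equation}
The term $E$ accounts for inertia, and is defined in \eqref{E} below. The next lemma says that each right-hand side $F$ is smaller, by a factor $\delta^{1/8}$, than the size allowed to the corresponding unknown.

\begin{lem}\label{l:F}
We have $V/(\lambda r)-1=\cO(\delta^{1/4})$ and
$$
F_h=\cO(\delta^{\frac38}\varpi),\qquad F_w=\cO(\delta^{\frac48}\varpi),\qquad F_R=\cO(\delta^{\frac{10}8}\varpi),\qquad F_\beta=\cO(\delta^{\frac98}\varpi).
$$
\end{lem}
\begin{p}
The bound for $F_\beta$ follows from $a_j/\lambda=(-1)^j+\cO(\delta^{1/2})$. For the others, we use the quantity
$$
\ee=(h,\,w,\,\d_s\pp,\,\d_s\phi_j,\,\d_s\log\lambda)=\cO(\delta^{1/4}\varpi).
$$

\emph{The integral terms.} We estimate $F_w$ and $F_R$ near a depth $s_1$. By a partition of unity, we cut the integrals into arcs of length a small multiple of $r'$. The arcs that contain, or are adjacent to, the point of evaluation are handled by Lemma \ref{l:layer} after rescaling. On the other arcs we have $|X-X'|\ge c\max(r,r')$. There the integrand is a smooth function of $X$, $X'$, $X'_\xi$ and $U'$.

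The kernel of $\cN$ is $O(r^2/r'^3)\,d\xi'$ if $r'\gg r$, and $O(1/r')\,d\xi'$ if $r'\ll r$. Moreover $|U'|\le C\lambda'r'$. So an arc at depth $s_1+k$ contributes to $F_w$ the factor $\delta e^{-|k|}\lambda'/\lambda$, times a function with bounded derivatives of the following arguments: $\delta$, the restrictions of $h$, $w$, $\pp$ to the two arcs, and the differences $\phi_j-\phi_j(s_1)$. Only $|k|\le C$ contributes to $F_R$.

All the differences $\phi_j-\phi_j(s_1)$, $\pp-\pp(s_1)$ and $\log(\lambda/\lambda(s_1))$ are integrals of components of $\ee$. Hence $F_w$ and $F_R$ are functions of $(\delta,\pp(s_1),\ee)$. The ratios of the values of $\lambda$, $\varpi$ and $W_j$ at depths $s_1$ and $s_1+k$, and any power of $k$, are absorbed by $e^{-|k|/2}$. Taylor's formula along $\vartheta\ee$, $0\le\vartheta\le1$, thus shows that setting $\ee=0$ changes $F_w$ and $F_R$ by $\cO(\delta\cdot\delta^{1/4}\varpi)$.

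Let now $\ee=0$, so that $A$ and $B$ are constant. For $L\le|\xi|\le1$, the curves and the velocities differ from \eqref{rays} by a relative error $O(L^2/r^2)$. Put $\varpi_0=e^{-s_1/2}+e^{-|s_1-s_c|/2}$. Replacing the curves by the four rays changes $F_w$ by $O(\delta\varpi_0)$. By Lemma \ref{l:wedge}(b),
$$F_w=O(\delta\varpi_0+\delta^2).$$
In $\mathcal I$, the term of order $\delta$ vanishes \emph{before} this replacement. Indeed, for $\delta=0$ we have $X_-=-X_+$ and $U_-=-U_+$, so the two integrals are equal, while $m_++m_-=O(\delta^2)$. By Lemma \ref{l:wedge}(c),
$$F_R=O(\delta^2\varpi_0+\delta^3).$$
When $s_1$ is at a bounded distance from $0$ or $s_c$, these two bounds hold without any replacement. All the remainders are smooth in $\pp(s_1)$, with derivatives of the same size. Since $\varpi\ge\delta^{3/2}$, we get \eqref{O} for $j=0$. The derivatives $\hat\d_t$ act on $Y$ and $n$ at no cost. When they act on $L$, they come with a factor $e^{-|s_1-s_c|/4}$, and cost at most $W_j(s_1)$ by \eqref{Lt}.

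\emph{The kinematic terms.} The quantities $V/(\lambda r)$ and $F_h$ are smooth functions of $\delta$, $\pp$, $\ee$ and $LL_t/(\lambda r^2)$. For $|\xi|\ge1$ they also depend on $e^t\lambda-1$ and $L^2$. By \eqref{adiab} and Lemma \ref{l:slow}, the last three arguments are $\cO(\delta\varpi)$, and we drop them.

If all the other arguments except $h$ vanish, \eqref{kin} reads $D_t\tilde y=\lambda J\tilde y$. It is solved by $h=0$, $V=\lambda r$. Since $J$ is traceless, the linearized equation conserves $\det(ry_\xi,rhn)=-r^2h$. Hence $F_h=O(h^2)$ in that case. This gives the bound for $V$, and
$$F_h=F_h|_{\ee=0}+\cO(\delta^{3/8}\varpi),$$
the largest error being due to $w$. Finally $F_h|_{\ee=0}=O(\delta+|\pp|)$. For $L\le|\xi|\le1$ it differs by $O((\delta+|\pp|)L^2/r^2)$ from its value on the rays, which is $O(\delta^2)$ by Lemma \ref{l:wedge}(a). So $F_h|_{\ee=0}=\cO(\delta^{1/2}\varpi)$.
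\end{p}

We record three further consequences of this decomposition.
\begin{itemize}
\item[(P1)] The variable $s$ enters $\mathcal I$ only through $\chi'$. Hence $n$ derivatives in $s$ of $F_R$ involve only $n-1$ derivatives of $(R,\beta)$, and no additional regularity of $(h,w)$.
\item[(P2)] The curves do not depend on $(w,R)$, and $\cN$, $\mathcal I$ are linear in $U$. Hence the derivative of $(F_w,F_R)$ with respect to $(w,R)$ is bounded by $C\delta$ for the norm $\sup e^{-s/20}|\cdot|_0$.
\item[(P3)] Let $\cP$ be the derivative of $F_h$, $F_w$ or $\varpi\log V$ with respect to $(h,w)$. Let $\psi(\xi)$ be a scalar function on each curve, with $(r\d_\xi)^j\psi$ bounded for $j\le3$. Then, for every $\iota>0$,
$$
[\psi\cP\dot\x-\cP(\psi\dot\x)]_{2,k}\le\iota\|\dot\x\|_{2,k}+C_{\iota,\psi}\|\dot\x\|_{1,k}.
$$
\end{itemize}
To see (P3), consider an interval of length $\iota r$ around a point $\xi_0$, and a cut-off $\varsigma$ equal to $1$ on the doubled interval. On the first interval, the contribution of $(1-\varsigma)\dot\x$ involves only smooth kernels, and is bounded by $C_\iota\|\dot\x\|_{1,k}$. For $\varsigma\dot\x$, we may replace $\psi$ by $\psi-\psi(\xi_0)=O(\iota)$. The terms that contain the top H\"older seminorm then have a factor $O(\iota)$. The others are handled by interpolation between $l=1$ and $l=2$.

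\subsection{The transport equations}

From now on $\x$ depends on time and satisfies
\begin{equation}\label{ball}
\sup_t\|\d_t^j\x\|_{2,j}\le2\quad(0\le j\le3),\qquad\bigl\|\,\|\d_t^4\x\|_{2,4}\bigr\|_{L_2(-1,1)}\le2 .
\end{equation}
By the chain rule, $f=\cO(g)$ then implies $|\d_t^jf|_2\le CgW_j$ for $j\le4$. Such bounds are always meant uniformly in time for $j\le3$, and with a factor bounded in $L_2(-1,1)$ for $j=4$. In particular, by Lemma \ref{l:slow} and \eqref{adiab},
\begin{equation}\label{doppler}
|V\d_t^j(V^{-1})-1|_2+|\lambda\d_t^j(\lambda^{-1})-1|_2\le C\delta^{1/4}\lambda\qquad(1\le j\le4).
\end{equation}

Let $\chi^f(t,\xi)$ be smooth, equal to $\chi(\xi/L)$ for $|\xi|\le1$, and independent of $t$ elsewhere. Put $\chi^b=1-\chi^f$. Let $\Sigma^f$ be the union of the forward characteristics of $D_t$ issued from the support of $\chi^f$. Define $\Sigma^b$ in the same way with $\chi^b$ and backward characteristics.

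\begin{lem}\label{l:transport}
Let $D_tH=\lambda r^2g$. Assume either that $g$ is supported in $\Sigma^f$ and $H|_{t=-1}=0$, or that $g$ is supported in $\Sigma^b$ and $H|_{t=1}=0$. Then, for $l=1,2$ and $p=2,\infty$,
$$
\bigl\|[r^{-2}H]_{l,k}\bigr\|_{L_p(-1,1)}\le C\bigl\|[g]_{l,k}\bigr\|_{L_p(-1,1)},
$$
with $C$ independent of $k$. The same estimate, with $\beta_j$ in place of $r^{-2}H$, holds for $\lambda^{-1}\d_t\beta_j+2(-1)^j\beta_j=g$ with $\beta_2|_{t=-1}=0$ or $\beta_1|_{t=1}=0$.
\end{lem}
\begin{p}
We treat the forward case. The backward case is symmetric, with $r-\xi$ in place of $r+\xi$. Below, $o(1)$ stands for a quantity that is small with $\delta$.

The curve $\xi=-L(t)$ is crossed by the characteristics from left to right. So, on $\Sigma^f$, either $-L\le\xi\le1$ or $r\ge c$. In the first region $r+\xi$ is comparable to $r$, and $D_t\log(r+\xi)=\lambda(1+o(1))$ by \eqref{adiab}. In the second one, $\lambda$ is bounded and the time spent is at most $2$.

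Follow a characteristic backward from time $t$ to time $t'$ within $\Sigma^f$, and let $\vartheta=\int_{t'}^t\lambda$. The depth increases by $(1+o(1))\vartheta+O(1)$. Hence $r^2$ is multiplied by at most $Ce^{-1.9\vartheta}$. By \eqref{adiab} and \eqref{doppler}, the weight $\varpi W_k$ changes by a factor at most $Ce^{\vartheta/3}$, and $\lambda$ by a factor at most $Ce^{\vartheta/10}$.

Next, $V_\xi-D_t\log r=o(1)\lambda$. Therefore $r^i\d_\xi^iH$, for $i=1,2$, solves a transport equation with a zero order coefficient $o(1)\lambda$. Its source is bounded by $C\lambda$ times the sum of $r^2|g|_l$ and of the lower derivatives. The same holds for the scaled H\"older quotient of $\d_\xi^lH$ between two characteristics, as long as their distance is a small multiple of $r$. Once the distance is larger, the quotient is bounded by the supremum norms. Integrating these equations in turn, we obtain
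$$
[r^{-2}H]_{l,k}(t)\le C\sup\int_{-1}^te^{-\vartheta}\lambda\,[g]_{l,k}(t')\,dt',
$$
the supremum being over the characteristics.

Let $\lambda_0$ be the value of $\lambda$ on the characteristic at time $t$. On the set $j-1\le\vartheta\le j$ we have $\lambda\le Ce^{j/10}\lambda_0$ and $t-t'\le Cje^{j/10}/\lambda_0$. So the integral is bounded by the Hardy-Littlewood maximal function of $[g]_{l,k}$ at $t$, and the estimate follows.

For $\beta_j$, the solution is given by the kernel $\lambda e^{-2\vartheta}$ at fixed $s$. Its $s$-derivatives cost only powers of $\vartheta$, and the same argument applies.
\end{p}

\section{Estimates for the velocity}\label{s:velocity}

Let $\x$ satisfy \eqref{ball}, and let $z(t)\in\R^2$ satisfy $\|z\|_{H^6}\le2\ell^{1/4}$. Assume that $\x$ and $z$ are smooth in $t$, that $R$ and $\beta$ are smooth in $s$, and that all of them vanish near $t=\pm1$. For $N\ge4$ we put
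\begin{align*}
\cA_N&=\bigl\|\,\|\d_t^N\x\|_{2,k_N}\bigr\|_{L_2},\\
\cB_N&=\bigl\|e^{-s/200}|\d_t^{N+1}(h,\beta)|_1\bigr\|_{L_2L_\infty}+\|z\|_{H^{N+1}},\\
\cC_N&=\bigl\|e^{-s/20}|\d_t^{N+1}(w,R)|_0\bigr\|_{L_2L_\infty},\\
\cD_N&=\bigl\|e^{-s/10}|\d_t^{N+2}(h,\beta)|_0\bigr\|_{L_2L_\infty}+\|z\|_{H^{N+2}},
\end{align*}
and $\cL_N=1+\cA_N+\cB_N+\cC_N+\cD_N$. Here $k_4=4$, and the other $k_N$ are chosen in Section \ref{s:smooth}.

From now on, $C_0$ denotes constants as in Section \ref{s:coord}, which are also independent of $N$ and $k_N$. The constants $C$ may depend on $\delta$, $s_0$ and $\rho_\pm$. For $N\ge5$ they may also depend on $N$, on $\ell$ and on the \emph{lower levels}. By this we mean $\cL_4,\dots,\cL_{N-1}$, and bounds in $L_2(-1,1)$, with weights polynomial in $s$, for the $s$-derivatives of $\d_t^j(R,\beta)$, $j<N$. Bounds that are uniform in time follow from $L_2$ bounds on one more time derivative. This costs a power of $1+s$, since by \eqref{Lt} the scale $r$ stays comparable to itself on time intervals of length $c(1+\s)^{-2}$.

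\subsection{A derivative tangent to the interfaces}

For a small fixed $c$, the tubes $\pm(y+\nu n)$, $|\nu|\le3cr$, are embedded, are disjoint and avoid the origin. Extend $r$, constant in $\nu$ on the tubes, to a smooth function $\rr\le e^5$ of $\hat y\in\R^2$. We take it comparable to $\min(|\hat y|+L,1)$, with the corresponding scale-invariant bounds, and equal to $e^5$ for large $\hat y$. Put $s=5-\log\rr$.

Outside the tubes let $\Psi_t(\hat y)=z+\ell B(s)\hat y$. At the point $\pm(y+\nu n)$ of a tube let
$$
\Psi_t=z\pm\ell B(s)\bigl(y+\nu n+\varsigma(\nu/r)\,r\,g_\pm^{\nu}\,n\bigr).
$$
Here $\varsigma\in C_c^\infty(-c,c)$ equals $1$ near $0$, and $g^\nu$ is the convolution of $g$ in $\xi$ with an even mollifier of width $|\nu|$. The derivative of $\Psi_t/\ell$ is close to $B(s)$, and $\Psi_t$ is affine near infinity. So $\Psi_t$ is a $C^{2,\gamma}$ diffeomorphism of the plane, and $\Psi_t/\ell$ is uniformly bi-Lipschitz. In particular the curves $z+\ell X_\pm$ bound disjoint domains $D_\pm(t)$, at a distance comparable to $\ell L$.

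Consider the field $\d_t\pm\tilde\varsigma(\nu/r)\,y_t\cdot\nabla_{\hat y}$, where $\tilde\varsigma\in C_c^\infty(-3c,3c)$ equals $1$ on $[-2c,2c]$. Let $Z=\d_t+\cc\cdot\nabla$ be its image under $\Psi$. Then $Z$ is tangent to the curve $x=z(t)$, and on the interfaces it is the time derivative at fixed $\xi$. For $|x-z|\ge C\ell$ we have $\cc=\dot z$. So $Z$ is defined on $\T^2$, and the matrices $\Theta_j=\nabla Z^jx$, $j\ge1$, vanish for $|x-z|\ge C\ell$.

A \emph{local} norm will mean a piecewise H\"older norm on a ball of radius $c\ell\rr$, after rescaling the ball to unit size. The map $\Psi$ depends only on $h$, $\beta$ and $z$. Its formula gives the following bounds, each with a factor whose norm in $L_2(-1,1)$ is at most $C\cL_N$:
\begin{equation}\label{Theta}
\begin{array}{ll}
(\ell\rr)^{-1}Z^j(x-z)\mbox{ is locally }O((1+s)^C)\mbox{ in }C^{1,\gamma}&\mbox{if }j\le N,\\[.5ex]
(\ell\rr)^{-1}Z^j(x-z)\mbox{ is locally }O(e^{s/200})\mbox{ in }C^{1,\gamma}&\mbox{if }j=N+1,\\[.5ex]
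(\ell\rr)^{-1}Z^j(x-z)\mbox{ is locally }O(e^{s/10})\mbox{ in }C^{\gamma}&\mbox{if }j=N+2,\\[.5ex]
\Theta_{N+2}=O\bigl(e^{s/10}(1+\rr/|\nu|)^{1/4}\bigr).&
\end{array}
\end{equation}
The last line comes from the mollification, and $\rr/|\nu|$ is omitted outside the tubes. The first two lines only involve $1+\cA_N+\cB_N$. Thus $\|\Theta_j\|_{L_2L_q}\le C\cL_N\ell^{2/q}$ for all finite $q$ if $j\le N$, for $q<400$ if $j=N+1$, and for $q\le3$ if $j=N+2$.

\subsection{Energy estimates}

Fix $\zeta(t)\in C_c^\infty(-\frac34,\frac34)$, with values in $[0,1]$ and equal to $1$ on $[-\frac12,\frac12]$. We prescribe the coefficients
$$
\rho=1+\zeta\sum_\pm(\rho_\pm-1)1_{D_\pm},\qquad\mu=1+\zeta\sum_\pm m_\pm1_{D_\pm},
$$
and we solve the last two equations of \eqref{NSE} with $v=\bar v$ at $t=-1$. At this stage the drops are not transported by $v$. Let $\tilde v=v-\bar v$, and let $\tilde Q$ be the difference of the pressures, with mean zero. Put $v_n=Z^n\tilde v$ and $Q_n=Z^n\tilde Q$.

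\begin{lem}\label{l:energy}
If $\ell$ is small in terms of $\delta$, $s_0$, $\rho_\pm$ and $\cL_4$, then $v$ exists on $[-1,1]$ and is unique. For $n\le N+1$ and $2\le p<100$,
$$
\|v_{n+1}\|_{L_2L_2}+\|v_n\|_{L_\infty H^1}\le\Gamma_N\ell,\qquad\|\nabla v_n,Q_n\|_{L_2L_p}\le\Gamma_N\ell^{2/p}.
$$
For $n\le N$ the last bound also holds in $L_\infty L_p$. Here $\Gamma_4$ depends on $\cL_4$ but not on $\ell$, and $\Gamma_N\le C\cL_N$ for $N\ge5$.
\end{lem}
\begin{p}
For fixed $\ep$, the Piola transform associated with $\Psi$ turns the problem into a parabolic equation on a fixed space of divergence-free fields. Its coefficients are smooth in time and its source vanishes near $t=-1$. Galerkin's method gives a unique local solution, smooth in time with values in $H^1$. It remains to prove the estimates. We have
$$\rho v_1-\div(2\mu\,\D v_0)+\nabla Q_0=f_0+\div F_0,$$
with $F_0=2(\mu-1)\D\bar v$ and
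$$
f_0=-\rho\bigl((v-\cc)\cdot\nabla\tilde v+\tilde v\cdot\nabla\bar v\bigr)-(\rho-1)(\bar v_t+\bar v\cdot\nabla\bar v).
$$
The functions $Z^j(\rho-1)$ and $Z^j(\mu-1)$ are bounded and supported in the drops. We apply $(Z+\div\cc)^n$, using the identities
$$
(Z+\div\cc)\,\d_if=\d_i\bigl((Z+\div\cc)f\bigr)-\d_k(f\,\d_i\cc^k),\qquad Z\d_if=\d_iZf-\d_i\cc^k\d_kf .
$$
This gives
\begin{equation}\label{vn}
\rho v_{n+1}-\div(2\mu\,\D v_n)+\nabla Q_n=f_n+\div F_n,\qquad\div v_n=g_n .
\end{equation}
The terms $F_n$ and $g_n$ are supported in $|x-z|\le C\ell$. Up to bounded factors, $F_n$ is a sum of products $\Theta_{j_1}\cdots\Theta_{j_m}$ times $\nabla v_j$, $Q_j$ or $Z^j\nabla\bar v$. Here $j+\sum j_i\le n$, and $j<n$ in the first two cases. The term $g_n$ is of the same form, with $\nabla v_j$ only. The mean of $Q_n$ is also given by such products. The term $f_n$ consists of $Z^nf_0$ and of similar products with $Z^jf_0$ or $v_{j+1}$, $j<n$.

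We argue by induction on $n$. In each product, all the factors but one are bounded uniformly in time. By \eqref{Theta} and H\"older's inequality,
$$\|F_n,g_n\|_{L_2L_p}\le\Gamma_N\ell^{2/p}\qquad(2\le p<100).$$
For the product containing $\Theta_{N+1}$ we use that $\|\nabla v_0,Q_0\|_{L_\infty L_{200}}\le\Gamma_4\ell^{1/100}$. This follows from Lemma \ref{l:stokes}(a) once the step $n=1$ is done. In the same way,
\begin{align*}
|ZF_n|&\le C\Theta\,(|\nabla v_n|+|Q_n|)+P_n,\qquad|g_{n+1}|\le C\Theta|\nabla v_n|+P_n,\\
\|f_n\|_{L_2}&\le\mathsf a(t)\|v_n\|_{H^1}+C\|\tilde v\cdot\nabla v_n\|_{L_2}+\|P_n\|_{L_2}.
\end{align*}
Here $\Theta=|\Theta_1|+1_{|x-z|\le C\ell}$, $\|P_n\|_{L_2L_2}\le\Gamma_N\ell$, and $\mathsf a$ is bounded in $L_2(-1,1)$ in terms of $n$ and $\cL_4$. Lemma \ref{l:stokes}(a) gives
\begin{equation}\label{ell}
\|\nabla v_n,Q_n\|_{L_p}\le C\bigl(\|v_{n+1},f_n\|_{L_2}+\|F_n,g_n\|_{L_p}\bigr).
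\end{equation}

We test \eqref{vn} with $v_{n+1}=Zv_n$. For a large constant $C_1$, the energy
$$
e_n=\int\bigl(\mu|\D v_n|^2+F_n:\nabla v_n+|v_n|^2+C_1|F_n|^2\bigr)\,dx
$$
is comparable to $\|v_n\|_{H^1}^2+\|F_n\|_{L_2}^2$. The pressure contributes $\int Q_ng_{n+1}$, so no term is quadratic in $Q_n$. We obtain
\begin{multline*}
e_n'+c\|v_{n+1}\|_{L_2}^2\le Ce_n+C\|f_n,P_n\|_{L_2}^2+C\|P_n\|_{L_2}\|Q_n\|_{L_2}\\
+C\|\Theta\|_{L_4}\|\nabla v_n,Q_n,F_n\|_{L_4}\,e_n^{1/2}.
\end{multline*}
We insert \eqref{ell} and $\|\Theta\|_{L_4}\le C\ell^{1/2}$. For $n\le1$, the term $\|\tilde v\cdot\nabla v_n\|_{L_2}\le C\|\tilde v\|_{H^1}\|\nabla v_n\|_{L_4}$ is absorbed as long as $\|\tilde v\|_{H^1}$ is small. For $n\ge2$ we already know that $\tilde v$ is bounded. Young's and Gronwall's inequalities give $e_n+\int\|v_{n+1}\|_{L_2}^2\le\Gamma_N^2\ell^2$. For $n=0$ and $\ell$ small, this justifies the smallness of $\tilde v$ by continuity. The other bounds follow from \eqref{ell}.
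\end{p}

\subsection{The inertial term}

Near the drops, let $u=v-\mathcal G\,\div(2(\mu-1)\D v)$, where $\mu-1$ is restricted to one period. We define $E=E_\pm$ by
\begin{equation}\label{E}
\pm\lambda rBE_\pm=\frac{u(z+\ell X_\pm)-u(z)}\ell-e^{-t}A_*X_\pm,
\end{equation}
and we put $\cE_N=\|e^{-s/20}|\d_t^{N+1}E|_0\|_{L_2L_\infty}$.

\begin{lem}\label{l:E}
{\rm(a)} We have $[\d_t^jE]_{2,j}\le\Gamma_4\ell^{1/4}$ for $j\le4$, and $\cE_4\le\Gamma_4\ell^{1/4}$.

{\rm(b)} Let $N\ge5$ and $\iota>0$. There is a linear operator $\cP_E$, with $[\cP_E\dot\x]_{l,k}\le\Gamma_4\ell^{1/4}\|\dot\x\|_{l,k}$ for $l=1,2$ and all $k$, and with property {\rm(P3)}, such that
$$
\bigl\|[\d_t^NE-\cP_E\d_t^N\x]_{2,0}\bigr\|_{L_2}+\|v_{N+1}\|_{L_2C^\gamma}\le\iota\cL_N+C_\iota .
$$
Moreover $\cE_N\le\iota\cL_N+C_\iota(1+\cA_N+\cB_N)$.
\end{lem}
\begin{p}
We have $u-\bar v=u^\sharp+u^\flat$. Here $u^\flat$ comes from the difference between the periodic and the plane fundamental solutions. It is the integral of $(\mu-1)\D v$ against a smooth kernel. All the bounds below hold for it, by differentiation under the integral sign. The field $u^\sharp$ is periodic and divergence free, and
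\begin{equation}\label{usharp}
-\Delta u^\sharp+\nabla P=f,\qquad f:=f_0-\rho v_1=-\div(2\mu\,\D\tilde v+F_0)+\nabla\tilde Q .
\end{equation}

\emph{Step 1: bounds for $M=\nabla u-e^{-t}A_*$.} Let $j\le4$. By Lemma \ref{l:energy}, $Z^jf=O(\ell^{2/5})$ in $L_5$. We apply Lemma \ref{l:stokes}(b) to \eqref{vn} on balls of radius $c\ell\rr$, for $n=0,\dots,j$ in turn. This bounds $\nabla v_n$ locally in $C^\gamma$ by $O(\rr^{-1/4})$. As $v_{j+1}\in W^1_{99}\subset C^\gamma$, the same bound holds for $Z^jf$.

Each $\d_ku^\sharp$ solves the Stokes system with the right-hand side $\d_kf$, which is in divergence form. We commute with $Z$ as in \eqref{vn}. Lemma \ref{l:stokes}(a) gives $Z^j\nabla u^\sharp=O(\ell^{2/5})$ in $W^1_4\subset L_\infty$. Lemma \ref{l:stokes}(b) gives the same bound locally in $C^{1,\gamma}$, because the data are multiplied by the radius $\ell\rr$ in the rescaling. Also, the time derivatives of $\nabla\bar v(z+\ell X)-\nabla\bar v(0)$ are $O(\ell^{1/4})$. Therefore
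\begin{equation}\label{M}
Z^jM=O(\Gamma_4\ell^{1/4})\quad\mbox{locally in }C^{1,\gamma},\quad\mbox{for }|x-z|\le C\ell,\ j\le4 .
\end{equation}

For $j=N\ge5$, the same argument uses the following quantities: $\Theta_N$ and $Z^{N+1}x$ locally in $C^\gamma$, $(\nabla v_N,Q_N)$ in $L_p$, and $v_{N+1}$ in $C^\gamma$. All but the last one belong to the level $N-1$. Since $W^1_{99}$ embeds compactly in $C^\gamma$, and $\|v_{N+1}\|_{L_2L_2}\le C$ by the level $N-1$, we have $\|v_{N+1}\|_{L_2C^\gamma}\le\iota\cL_N+C_\iota$. Hence $Z^NM$ is bounded by $\iota\cL_N+C_\iota$, locally in $C^{1,\gamma}$ and in $L_2$ in time.

\emph{Step 2: $N$ derivatives of $E$.} The right-hand side of \eqref{E} is $\ell^{-1}\int M\,dx$, along the image under $\Psi$ of the segment $[0,\pm y(t,0)]$ followed by the reference curve. Its $N$-th time derivative is
$$
\ell^{-1}\sum_j\binom Nj\int Z^{N-j}M\;d(Z^jx),
$$
and its $\xi$-derivative is $MX_\xi$. The time derivatives of $X/r$, $B$, $\log r$ and $\log\lambda$ grow at most like powers of $s$. These are absorbed by the factor $1/\lambda$ in $E$. So \eqref{M} gives the first part of (a).

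For $N\ge5$, let $\cP_E\d_t^N\x$ collect the terms in which $\d_t^N\x$ appears through $Z^Nx$, $B$ or $\lambda$. They contain $M$ undifferentiated, which gives the factor $\Gamma_4\ell^{1/4}$. At the top order in $\xi$, $\cP_E$ acts on $h$ by multiplication, so (P3) holds. The other terms are covered by Step 1 and by the lower levels.

\emph{Step 3: $N+1$ derivatives of $E$.} By Morrey's inequality, the local $C^\gamma$ norm of $Z^{N+1}u^\sharp(x)-Z^{N+1}u^\sharp(z)$ is at most $C(\ell\rr)^{19/20}\|\nabla Z^{N+1}u^\sharp\|_{L_{40}}$. For $N=4$ we use the first expression of $f$ in \eqref{usharp}. It gives $Z^jf=O(\ell)$ in $L_2L_2$ for $j\le5$, hence $\|\nabla Z^5u^\sharp\|_{L_2L_{40}}\le\Gamma_4\ell$. This completes (a).

For $N\ge5$ we use the second expression, which gives
$$\|\nabla Z^{N+1}u^\sharp\|_{L_2L_{40}}\le C\bigl(1+\cA_N+\cB_N+\|\nabla v_{N+1}\|_{L_2L_{40}}\bigr).$$
Testing \eqref{vn}, for $n=N+1$, with $v_{N+1}$ yields
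$$\|\nabla v_{N+1}\|_{L_2L_2}^2\le C\cL_N(1+\cA_N+\cB_N).$$
We interpolate with the $L_2L_{99}$ bound of Lemma \ref{l:energy}, and obtain the estimate for $\cE_N$.
\end{p}

\section{Proof of Theorem \ref{th:main} -- existence}\label{s:existence}

\subsection{The fixed point}

Given $(\x,z)$ as in Section \ref{s:velocity}, we compute $X$, $U$, $V$, the functions $F$, the velocity $v$ and the term $E$. We then solve
\begin{equation}\label{solve}
\begin{array}{l}
(V^{-1}\d_t+\d_\xi)H^{f}=\zeta\chi^{f}rF_h,\qquad(V^{-1}\d_t+\d_\xi)H^{b}=\zeta\chi^{b}rF_h,\\[1ex]
\lambda^{-1}\d_t\hat\beta_j+2(-1)^j\hat\beta_j=\zeta F_{\beta,j},\\[1ex]
\d_t\hat z=\bar v(\hat z)+\zeta\bigl[v(z+\ell X_+)-\bar v(z)-\ell U_+\bigr]_{\xi=0}.
\end{array}
\end{equation}
The functions $H^f$, $\hat\beta_2$, $\hat z$ vanish at $t=-1$, and $H^b$, $\hat\beta_1$ vanish at $t=1$. We define $\Phi(\x,z)=(\x',z')$ by
$$
h'=\zeta r^{-2}(H^f+H^b),\quad w'=\zeta(F_w+E),\quad R'=\zeta F_R,\quad\beta'=\zeta\hat\beta,\quad z'=\zeta\hat z .
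$$
The norms of $h'$, $\beta'$, $z'$ are understood to include those of $r^{-2}H^f$, $r^{-2}H^b$, $\hat\beta$, $\hat z$. The corresponding quantities are denoted by $\cA_N',\dots,\cD_N'$.

If $H=H^f$, then $H_N=\d_t^NH$ satisfies
\begin{equation}\label{HN}
D_tH_N=N(\d_t\log V)H_N+V\d_t^N(\zeta\chi^frF_h)-\sum_{j=2}^N\binom NjV\d_t^j(V^{-1})\,H_{N+1-j}.
\end{equation}
All the terms are supported in $\Sigma^f$, and $H_N$ vanishes at $t=-1$. There are similar equations for $H^b$ and $\hat\beta_j$.

\begin{lem}\label{l:aux}
For $N\ge4$,
\begin{align*}
\cB_N'&\le C\bigl(1+\cA_N+\cA_N'+\|v_N\|_{L_2L_\infty}\bigr),\\
\cC_N'&\le C_0\delta\,\cC_N+C(1+\cA_N+\cB_N+\cA_N'+\cE_N),\\
\cD_N'&\le C\bigl(1+\cA_N+\cB_N+\cC_N+\cA_N'+\cB_N'+\|v_{N+1}\|_{L_2L_\infty}\bigr).
\end{align*}
For $N=4$ and $\ell$ small, $C$ depends neither on $\ell$ nor on $\cL_4$.
\end{lem}
\begin{p}
Write the transport equations as $\d_tH=V(\zeta\chi^{f,b}rF_h-H_\xi)$, and likewise for $\hat\beta$. Differentiate them $N$ times and take the norm $|\cdot|_1$, or $N+1$ times and take the norm $|\cdot|_0$. The loss in the weight is $\lambda$ times a power of $1+s$, which is at most $Ce^{s/200}$. The equation for $\hat z$ is differentiated in the same way. This gives the first and third inequalities.

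For the second one, differentiate $F_w$ and $F_R$ $N+1$ times. The terms with $\d_t^{N+1}(w,R)$ are bounded by (P2). The terms with $\d_t^{N+1}(h,\beta)$ are bounded in $|\cdot|_1$ by the decomposition in the proof of Lemma \ref{l:F}, where $e^{-|k|}$ also absorbs the weight $e^{s/200}$. The other terms involve at most $N$ time derivatives of $\x$.
\end{p}

Let $\mathcal K$ be the set of all $(\x,z)$ with the following properties. They are supported in $|t|\le3/4$, and $R=\beta=0$ for $s\ge\max s_c+2$. They satisfy \eqref{ball} with $1$ in place of $2$, and
$$
\|z\|_{H^6}\le\ell^{1/4},\qquad\cB_4\le K_1,\qquad\cC_4\le K_2,\qquad\cD_4\le K_3 .
$$
For fixed $\ep$, this set is convex, and compact for uniform convergence. Let $\mathcal J_\eta$ be a mollification of width $\eta$ in $t$. For $R$ and $\beta$ it also includes a one-sided mollification in $s$. If $\eta$ is small in terms of $\ep$, then $\mathcal J_\eta$ at most doubles each of our norms.

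\begin{prop}\label{p:fixed}
One can choose $K_1$, $K_2$, $K_3$ and $\ell$, independently of $\ep$, such that $\Phi\circ\mathcal J_\eta$ has a fixed point in $\mathcal K$ for all small $\eta$.
\end{prop}
\begin{p}
We apply Lemma \ref{l:transport} to \eqref{HN} for $N=0,\dots,4$ in turn. By \eqref{doppler}, $\d_t\log V=-1+O(\delta^{1/4}\lambda)$. The constant $-1$ is removed by considering $e^{Nt}H_N$, and the remainder is absorbed. The last sum in \eqref{HN} is bounded by \eqref{doppler} and the previous steps. We treat $\hat\beta$ in the same way. With Lemmas \ref{l:F} and \ref{l:E}(a), we get
$$
\|\d_t^j\x'\|_{2,j}\le C_0\delta^{1/8}+\Gamma_4\ell^{1/4}\qquad(j\le4).
$$
We fix $\delta$ so that $C_0\delta^{1/8}\le1/4$, for this and for the later constants $C_0$.

By Lemma \ref{l:energy} with $p=4$, the bracket in \eqref{solve} is $O(\Gamma_4\ell^{1/2})$ in $H^5(-1,1)$. As $\bar v(t,0)=0$, this gives $\|z'\|_{H^6}\le\Gamma_4\ell^{1/2}$. We now use Lemma \ref{l:aux}, with $\cA_4'$, $\cE_4$ and the norms of $v_4$, $v_5$ replaced by $1$, to choose $K_1$, $K_2$, $K_3$ in this order. This determines $\Gamma_4$. For $\ell$ small, those replacements are justified, and $\Phi\circ\mathcal J_\eta$ maps $\mathcal K$ into itself.

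The map is continuous. Indeed, along a uniformly convergent sequence in $\mathcal K$, the curves converge in $C^2$. By our bounds, we may pass to the limit along a subsequence in each of the problems that define $\Phi$, and each of them has a unique solution. Schauder's theorem concludes the proof.
\end{p}

\subsection{Back to the Navier-Stokes equations}

In Proposition \ref{p:smooth} below we show that all the norms $\cL_N$ of these fixed points stay bounded as $\eta\to0$. A subsequence thus converges to a fixed point of $\Phi$ which is smooth in $t$ and $s$. For $|t|\le1/2$ it solves \eqref{red}.

\begin{prop}\label{p:back}
For such a fixed point and $|t|\le1/2$, we have $v(z+\ell X_\pm)=\dot z+\ell U_\pm$, and the drops are transported by $v$. Hence $(\rho,v,Q)$ solves \eqref{NSE}.
\end{prop}
\begin{p}
The equation $R=F_R$ says that $\d_sA=\mathcal I$ for $s\le s_c$. Since $\s'\ge2$, integration from $s=0$ gives
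$$
A(\s)X=e^{-t}A_*X+\sum_im_i\int\chi(\s-\s')K^1(X,X_i')U_i' .
$$
The equation $w=F_w+E$ then becomes
$$
\Bigl(1+\frac{m_\pm}2\Bigr)U_\pm-\sum_im_i\int(K-K^0)(X_\pm,X_i')U_i'=\frac{u(z+\ell X_\pm)-u(z)}\ell\cdotp
$$
The term $K^0$ does not depend on the point. By Lemma \ref{l:bie}, $v(z+\ell X_\pm)-\ell U_\pm$ is therefore the same constant on both curves. By the last equation of \eqref{solve}, this constant is $\dot z$.

Next let $\tau_j=\d_t\phi_j-e_j^\perp\cdot Ae_j$. Then $\tau_j=0$ at $s=0$, and $\d_t\theta=-2q\sin\theta+\tau_2-\tau_1$. By \eqref{slow} and Lemma \ref{l:wedge}(d),
$$
\d_s\tau_j=(-1)^j\tfrac\kappa2G'(\theta)(\tau_2-\tau_1)+\bigl[\d_t\beta_j+2a_j\beta_j-\lambda\,e_j^\perp\cdot\cR R\cR^{-1}e_j\bigr].
$$
The bracket vanishes by the equation for $\beta_j$. Hence $\tau_j\equiv0$, which is \eqref{proj}. The equation for $h$ is now equivalent to $X_t+VX_\xi=U$. So $D_t(z+\ell X_\pm)=v(z+\ell X_\pm)$.
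\end{p}

\section{Proof of Theorem \ref{th:main} -- smoothness and collision}\label{s:smooth}

\subsection{Time derivatives of all orders}

The parameters $\delta$, $s_0$ and $\ell$ are now fixed. The difficulty is the first term on the right-hand side of \eqref{HN}, which is not small when $N$ is large. It is of lower order for the norm $|\cdot|_1$. For the norm $|\cdot|_2$ we remove it with an integrating factor.

\begin{lem}\label{l:b}
Let $D_tb=\d_t\log V$ and $b|_{t=-1}=0$. Then $r^i\d_\xi^i\d_t^jb$ is bounded for $i+j\le3$, uniformly in $\ep$ and $\eta$.
\end{lem}
\begin{p}
By the proof of Lemma \ref{l:transport}, a characteristic spends a time $O(e^{-\alpha s/2})$ between the depths $s$ and $s+1$. So every power of $\s$ is integrable along it, with a uniform bound. For $j\le4$, $|V\d_t^j(V^{-1})|$ is bounded by a power of $\s$ times a function in $L_2(-1,1)$. It is thus integrable along characteristics too. In particular $b$ is bounded.

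The field $e^{-b}\d_t$ commutes with $V^{-1}\d_t+\d_\xi$. Hence
$$
D_t(e^{-b}\d_t)^jb=-V(e^{-b}\d_t)^j\d_t(V^{-1}).
$$
The right-hand side contains at most $j-1$ derivatives of $b$. The initial values are bounded, since $\x=0$ near $t=-1$ and $L(-1)\ge e^{-s_0-1}$. By induction, $\d_t^jb$ is bounded for $j\le3$. The other derivatives follow from $b_\xi=-\d_t(V^{-1})-V^{-1}b_t$.
\end{p}

\begin{prop}\label{p:smooth}
For each $N\ge4$ there are $k_N$ and $C_N$, independent of $\ep$, such that the fixed points of Proposition \ref{p:fixed} satisfy $\cL_N\le C_N$ when $\eta$ is small in terms of $N$ and $\ep$. Moreover, each $s$-derivative of $\d_t^j(R,\beta)$, $j\le N$, is bounded uniformly in $L_2(-1,1)$ with a weight polynomial in $s$.
\end{prop}
\begin{p}
A fixed point is smooth in $t$ and $s$, so all its norms are finite. The second assertion follows from the first, by induction on the number of $s$-derivatives. For $R$ one uses (P1). For $\beta$ one differentiates its equation in $s$: the top derivative of $\beta$ enters $F_\beta$ with a coefficient $O(\delta^{1/2})$, and is absorbed.

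The case $N=4$ is known. Let $N\ge5$, assume that the lower levels are bounded, and write $\x_N=\d_t^N\x$. By \eqref{O} and the chain rule,
$$\d_t^NF=DF[\mathcal J_\eta\x_N]+\mbox{lower order terms}.$$
The latter are bounded in $|\cdot|_2$ by a power of $1+s$ times a function bounded in $L_2(-1,1)$. We choose $k=k_N$ larger than all the powers that occur here and in \eqref{HN}. We write $\|\cdot\|_l$ for the norm of $\|\cdot\|_{l,k}$ in $L_2(-1,1)$.

By Lemma \ref{l:F}, the terms $DF[\mathcal J_\eta\x_N]$ contribute at most $C_0\delta^{1/8}\|\x_N\|_l$ to $\|\x_N\|_l$. The term $j=N$ of \eqref{HN} contains $\x_N$ too, through $D(\log V)[\mathcal J_\eta\x_N]\,H_1$. We have
$$
|D(\log V)[\dot\x]|_l\le C_0\delta^{1/4}(1+\delta^2s)W_k\|\dot\x\|_{l,k},\qquad|r^{-2}H_1|_2\le C_0\delta^{3/8}\varpi W_1 .
$$
Since $(1+\delta^2s)W_1\le C_0\lambda$, this term obeys the same bound. So does the corresponding term for $\hat\beta$, and so does $\cP_E\mathcal J_\eta\x_N$ since $\ell$ is small. \emph{These constants do not depend on $N$}, and all these terms can be absorbed.

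\emph{Step 1: the norm $\|\x_N\|_1$.} The quantity $|\d_t\log V|_2$ grows at most like a power of $s$. So there is a depth $s_N$ beyond which $N|\d_t\log V|_2\le\delta\lambda$. There the term $N(\d_t\log V)H_N$ is absorbed by Lemma \ref{l:transport}. For $s\le s_N$ we use
$$H_N=\d_t^{N-1}\bigl(V(\zeta\chi^{f,b}rF_h-H_\xi)\bigr),$$
which bounds $|H_N|_1$ by the lower levels. The same argument applies to $\hat\beta$. With Lemma \ref{l:E}(b), we get for every $\iota>0$
\begin{equation}\label{step1}
\|\x_N\|_1\le\iota\cL_N+C_\iota .
\end{equation}
For $R$ and $\beta$ the norms $\|\cdot\|_1$ and $\|\cdot\|_2$ coincide. It remains to treat $\x^\circ_N=\d_t^N(h,w)$.

\emph{Step 2: the norm $\|\x_N\|_2$.} On each curve let $\psi=e^{-Nb}$. By Lemma \ref{l:b}, $\psi$ and $1/\psi$ are bounded multipliers for $|\cdot|_2$. For fixed $\ep$ they are also equicontinuous in time in that norm. So $\|\psi\mathcal J_\eta\x_N^\circ\|_2\le3\|\psi\x_N^\circ\|_2$ for small $\eta$.

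By the definition of $b$, the function $\psi H_N$ solves \eqref{HN} without the first term on the right, and with the other terms multiplied by $\psi$. We apply Lemma \ref{l:transport} to it, and we multiply the equation for $\d_t^Nw$ by $\psi$. By (P3) and Lemma \ref{l:E}(b), the factor $\psi$ can be moved onto $\x_N^\circ$ in all the top order terms. We obtain
$$
\|\psi\x_N^\circ\|_2\le C_0\delta^{1/8}\|\psi\x_N^\circ\|_2+\iota\cL_N+C_\iota\bigl(1+\|\x_N\|_1\bigr).
$$
Using \eqref{step1} with a smaller value of $\iota$, we conclude that for every $\iota>0$,
\begin{equation}\label{step2}
\cA_N\le\iota\cL_N+C_\iota .
\end{equation}

\emph{Step 3: the other norms.} Lemmas \ref{l:aux} and \ref{l:E}(b) give $\cB_N\le C(1+\cA_N)$ and, for every $\iota'>0$,
$$\cC_N+\cD_N\le\iota'\cL_N+C_{\iota'}(1+\cA_N+\cB_N).$$
With $\iota'=1/2$ we get $\cL_N\le C(1+\cA_N)$. Then \eqref{step2} gives $\cL_N\le C_N$.
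\end{p}

\subsection{End of the proof}

By Propositions \ref{p:fixed}, \ref{p:back} and \ref{p:smooth}, for each $\ep$ we have a solution of \eqref{NSE} on $[-1/2,1/2]$, with bounds independent of $\ep$. Let $\ep\to0$. On compact subsets of $[-1/2,0)$, the function $L$ converges smoothly to $e^{-s_0-1/|t|}>0$. So a subsequence converges to a solution of \eqref{NSE} and \eqref{red} on $[-1/2,0)$. For this solution, $h$ and $w$ are $C^\infty$ in time with values in $C^{2,\gamma}$, and $z$, $R$, $\beta$ are $C^\infty$. All the $Z^nv$ are locally bounded in time with values in $W^1_{99}$.

We now gain regularity in space. Suppose that $h$ is $C^\infty$ in time with values in $C^{l,\gamma}$, for some $l\ge2$. Apply Lemma \ref{l:stokes}(b) to the equations \eqref{vn}, by induction first on the order of regularity and then on $n$. This shows that every $v_n$ is piecewise $C^{l,\gamma}$. By Proposition \ref{p:back}, $U$ is then $C^\infty$ in time with values in $C^{l,\gamma}$. The same follows for $w$, $V$ and $F_h$. Since $V>0$, the equation
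$$\d_\xi(r^2h)=rF_h-V^{-1}\d_t(r^2h)$$
shows that $h$ is $C^\infty$ in time with values in $C^{l+1,\gamma}$. By induction, the solution is a smooth two-drop flow on $[-1/2,0)$, the initial time included.

Since $\Psi_t/\ell$ is uniformly bi-Lipschitz, the distance between the drops is comparable to $\ell L(t)=\ell e^{-s_0}e^{-1/|t|}$. For $|\xi|\le L$, the curve $X_\pm/L$ is $O(\delta^{1/4})$-close in $C^2$ to a rotated copy of a fixed arc of hyperbola. So the curvature of each interface at its tip is comparable to $1/(\ell L)$. Finally, at $\xi=0$,
$$
U_+-U_-=A(X_+-X_-)+O(\delta^{3/8}\lambda L),
$$
and $\cR^{-1}A\cR/\lambda$ is close to the invertible matrix $A_*$. Therefore
$$\|\nabla v(t)\|_{L_\infty}\ge c\lambda(t,s_c)\ge cL^{-\alpha/2}$$
by Lemma \ref{l:slow}. In the original variables $|t|$ is replaced by $(T-t)/(2T)$. Theorem \ref{th:main} is proved, and Theorem \ref{th:law} with it.

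\section{Appendix}

We prove Lemma \ref{l:layer}. Let $\Delta X=(X(\xi')-X(\xi))/(\xi'-\xi)$. It stays in a compact subset of an open half-plane. There the form $K$ has a smooth primitive, that is $K=d_{\xi'}\mathsf m(\Delta X)$. If $X\in C^{2,\gamma}$, this kernel is $C^\gamma$, which gives the last assertion of the lemma.

In general, integration by parts turns the operator into $-\int\mathsf m(\Delta X)\,g\,d\xi'$, with $g=(\varsigma U)'\in C^{l-1,\gamma}$. Its Fr\'echet derivatives have the same form, with $X$ replaced by $\mathbf X=(X,\dot X_1,\dots,\dot X_n)$ and $\mathsf m$ by another smooth function. We have $\d_\xi\Delta\mathbf X=(\Delta\mathbf X-\mathbf X'(\xi))/(\xi'-\xi)$. So it suffices to bound in $C^{l-1,\gamma}$ the integrals
$$
{\rm p.v.}\int\frac{\mathsf f(\Delta\mathbf X)}{\xi'-\xi}\,g(\xi')\,d\xi',\qquad\mathsf f\mbox{ smooth}.
$$

Let $l=1$. If $\mathsf f(\Delta\mathbf X)$ is replaced by $\mathsf f(\mathbf X'(\xi'))$, we get the Hilbert transform of a compactly supported $C^\gamma$ function, which is $C^\gamma$. The difference has a kernel bounded by $C|\xi-\xi'|^{\gamma-1}$, whose $\xi$-derivative is bounded by $C|\xi-\xi'|^{\gamma-2}$. Such a kernel maps $L_\infty$ to $C^\gamma$.

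For $l=2$, we substitute $\xi'=\xi+\tau$ and differentiate once in $\xi$. This gives integrals of the same type, with $g'$ in place of $g$ or with $(\mathbf X,\mathbf X')$ in place of $\mathbf X$. The case $l=1$ applies to them. \hfill\rule{2.1mm}{2.1mm}

\end{document}
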